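\documentclass[10pt,a4paper,twoside]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\m}{{\mathfrak m}}
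\newcommand{\sExt}{{\mathcal E}xt}

\begin{document}

\title[Surface singularities of embedding dimension five]{On obstructions
and smoothings for normal surface singularities of embedding dimension
five}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section*{Introduction}

In this paper we show that normal surface singularities have arbitrary
versal base spaces already in embedding dimension five, the first in which
obstructions occur. We also show that five is the smallest embedding
dimension of a normal surface singularity that cannot be smoothed.

Let $X$ be a normal surface singularity of embedding dimension $e$. If
$e\le 4$, then by the Hilbert--Burch theorem the versal base space is
smooth and $X$ is smoothable (\cite{sch}). The same holds if $e=5$ and $X$
is Gorenstein (\cite{wal}). The first obstructed example, the cone over the
rational normal quartic (\cite{pi}), has $e=5$. For rational singularities
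with $e\ge 4$ Christophersen and Gustavsen (\cite{cg}) proved that
$$\dim T^2_X=(e-2)(e-4)+\dim T^2_{\widehat X}+c(X)\, ,$$
where $\widehat X$ is the blow up and $c(X)\ge 0$. So $T^2_X$ is non-zero
for all of them from $e=5$ on. For rational singularities with $e=5$ the
obstructions are completely understood. De Jong and van Straten (\cite{js})
showed that the base space is a smooth space times one member of an
explicit series $B(n)$.

Beyond the rational case one expects worse. Vakil (\cite{va}) proved that
every singularity defined over the integers appears, up to a smooth factor,
as the base space of an isolated Cohen--Macaulay threefold singularity.
There is no bound on the embedding dimension in his construction. Park and
Shin (\cite{ps}) have recently given a procedure that produces equations
for the base space of any normal surface singularity.

Smoothability has a parallel history, for which we refer to the survey
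\cite{gr2}. Rational surface singularities are smoothable (\cite{ar}).
Non-smoothable normal surface singularities were found by Mumford, Pinkham
and Wahl (\cite{mu}, \cite{pi}, \cite{wa}); the best known are the cones
over elliptic normal curves with $e\ge 10$. In codimension three there are
non-smoothable Cohen--Macaulay singularities of dimension zero (\cite{ia}),
one (\cite{gr1}) and three (\cite{s2}). We know of no earlier example of
dimension two.

Our result (Theorem~\ref{base} and Theorem~\ref{fibres}) is the following.

\begin{theorem*}
Let $B$ be a scheme of finite type over $\QQ$, let $b\in B(\CC)$ and let
$d_0$ be an integer. There is a normal surface singularity
$X\subset\CC^5$, the cone over a smooth projectively normal curve in
$\PP^4$, such that
\begin{enumerate}
\item[(i)] the versal base space of $X$ and the germ $(B_\CC,b)$ become
isomorphic after multiplying each with a smooth germ;
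\item[(ii)] every nearby fibre in every deformation of $X$ has a point
where all its equations in $\CC^5$ vanish to order at least $d_0$.
\end{enumerate}
\end{theorem*}

Part (i) concerns the whole base space with its scheme structure, not only
the homogeneous deformations. Part (ii) says in particular that $X$ is not
smoothable if $d_0\ge 2$.

The proof replaces $X$ by a pair $(R,E)$, where $R$ is the ring of a
hypersurface cone in $\CC^5$ and $E$ is a maximal Cohen--Macaulay
$R$-module. This is explained in Section~\ref{bourbaki}. It uses the
Bourbaki sequences of Herzog and K\"uhl (\cite{hk}); the effect of such
sequences on deformations is studied in general by Ile (\cite{il}). In
Section~\ref{construction} we construct $E$ as a sum of two modules. The
first comes from a curve on one of Vakil's surfaces. It carries the
singularity $(B,b)$ in weight zero and is unobstructed in positive weight.
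The second comes from a configuration of lines through the origin. It
obstructs every deformation of negative weight and no others. The idea of
removing negative weights by an auxiliary construction is taken from
Jelisiejew's work on Hilbert schemes of points (\cite{je}), where it gives
prescribed singularities up to retraction. Here we also control the
positive weights, and this is why we get the singularity itself.

\section{Preliminaries}\label{prelim}

\subsection{Results on deformation functors}
We work over $\CC$. The letters $A$ and $A'$ denote local Artin
$\CC$-algebras, and $A'\to A$ is a small extension with kernel $J$. We call
two complete local $\CC$-algebras {\it stably isomorphic} if they become
isomorphic after adjoining finitely many power series variables to each. We
use the same term for functors having such algebras as hulls (\cite{s1}).
If there is a smooth morphism between two functors with hulls, then they
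are stably isomorphic.

The affine cones we deform are smooth outside the origin. Their tangent and
obstruction modules have finite length, so it makes no difference whether
we deform them as affine schemes or as analytic germs.

The source of all singularities below is the following theorem; see
\cite[Theorem 1.1 and Section 4]{va}.

\begin{theorem}[Vakil]\label{vakil}
Let $B$ be a scheme of finite type over $\QQ$ and $b\in B(\CC)$. There is a
smooth projective surface $S$ with $\omega_S$ ample and $H^1(\cO_S)=0$,
such that the hull of $\Def_S$ is stably isomorphic to
$\widehat{\cO}_{B_\CC,b}$.
\end{theorem}

If $L$ is a line bundle on a smooth projective curve $C$, let $W_{C,L}$ be
the functor of deformations $(C_A,L_A)$ for which $H^0(L_A)\to H^0(L)$ is
surjective. This is a closed condition on the deformations of the pair, so
$W_{C,L}$ has a hull. The passage from surfaces to curves in the next lemma
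is due to Fantechi and Pardini (\cite{fp}) and is also used in \cite{va}.
We include the argument because we need the second statement.

\begin{lemma}\label{curve}
Given $(B,b)$, there are a smooth connected projective curve $C$ and a very
ample line bundle $L$ on it such that
\begin{enumerate}
\item[(i)] the hull of $W_{C,L}$ is stably isomorphic to
$\widehat{\cO}_{B_\CC,b}$;
\item[(ii)] the map $H^0(L)\otimes H^0(\omega_C\otimes L^{-1})\to
H^0(\omega_C)$ is surjective.
\end{enumerate}
\end{lemma}
\begin{proof}
Embed $S$ in $\PP^n$ by the complete linear system of a high power of
$\omega_S$, and let $C$ be a smooth member of $|\cO_S(l)|$ with $l\gg 0$.
Let $L$ be the restriction of $\cO_S(1)$, and let $F$ be the functor of
flags $C_A\subset S_A\subset\PP^n_A$. We claim that all maps in
$$\Def_S\leftarrow\Hilb_S\leftarrow F\to\Hilb_C\to W_{C,L}$$
are smooth. For the first, the line bundle lifts and $H^1(\cO_S(1))=0$. For
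the second, $\cO(C_A)\simeq\cO_{S_A}(l)$ since $H^1(\cO_S)=0$, and its
sections lift. For the third, liftings of $S_A$ containing a given $C_{A'}$
exist locally, and the obstruction to gluing them lies in
$H^1(\cN_{S/\PP^n}(-l))\otimes J=0$. The last is smooth because $C$ is
embedded by the complete system $|L|$. This proves (i).

For $l\gg 0$ the map $H^0(\cO_S(1))\otimes H^0(\omega_S(l-1))\to
H^0(\omega_S(l))$ is onto. Since $H^1(\omega_S)=0$, so is
$H^0(\omega_S(l))\to H^0(\omega_C)$. This proves (ii).
\end{proof}

\subsection{Modules on a hypersurface cone}
Let $P=\CC[x_0,\dots,x_4]$, let $f\in P_d$ define a smooth threefold
$Y\subset\PP^4$, and set $R=P/(f)$. We write $\m$ for the homogeneous
maximal ideal of either ring. Modules are finitely generated and graded,
and a subscript $k$ denotes the part of degree $k$. We collect four
standard facts.

Let $M'$ be a Cohen--Macaulay $R$-module of dimension $r$, with canonical
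dual $\omega_{M'}=\Ext_R^{4-r}(M',R(d-5))$. Its only local cohomology
module is $H^r_\m(M')$, the graded $\CC$-dual of $\omega_{M'}$. So for any
$M$ there is an exact sequence
\begin{multline}\label{local}
\Tor^R_{i-r}(M,\omega_{M'})_{-k}^*\to\Ext^i_R(M,M')_k\\
\to\Ext^i_Y(\widetilde M,\widetilde{M'}(k))\to
\Tor^R_{i-r+1}(M,\omega_{M'})_{-k}^*\, .
\end{multline}
The same holds with $P$ and $\PP^4$ in place of $R$ and $Y$.

If $E$ and $E'$ are maximal Cohen--Macaulay, their sheaves are vector
bundles on $Y$. Then \eqref{local} and Serre duality give
\begin{equation}\label{serre}
\Ext^2_R(E,E')_k^*\simeq\Ext^1_R(E',E)_{d-5-k}\, .
\end{equation}

We write $\Omega M$ for the {\it fourth} syzygy of $M$ in its minimal free
resolution over $R$. It is maximal Cohen--Macaulay, and for $i\ge 1$ the
group $\Ext^i_R(\Omega M,\Omega M')$ is the Tate cohomology of $M$ and
$M'$. Suppose $M$ is Cohen--Macaulay of dimension $4-c$, and set
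$M^\vee=\Ext^c_R(M,R)=\omega_M(5-d)$. Buchweitz's comparison of ordinary
and Tate cohomology (\cite[Theorem 6.2.5]{bu}) is then the exact sequence
\begin{multline}\label{tate}
\Ext^1_R(M,M')\to\Ext^1_R(\Omega M,\Omega M')\to\Tor^R_{c-2}(M^\vee,M')\\
\to\Ext^2_R(M,M')\to\Ext^2_R(\Omega M,\Omega M')\to
\Tor^R_{c-3}(M^\vee,M')\, .
\end{multline}

Finally there is the change of rings sequence
\begin{equation}\label{change}
\Ext^1_P(M,M)\to\Hom_R(M,M)(d)\to\Ext^2_R(M,M)\to\Ext^2_P(M,M)\, .
\end{equation}
We denote the image of the identity by $\chi_M\in\Ext^2_R(M,M)_{-d}$.

\subsection{Deformations of pairs}\label{pairs}
Let $\Def_{R,M}$ be the functor of pairs $(R_A,M_A)$, where $R_A$ is a
deformation of $R$ and $M_A$ is an $A$-flat $R_A$-module lifting $M$. We
may always write $R_A=P_A/(f_A)$, where $P_A=P\otimes A$.

Fix a lifting $R_{A'}$. The obstruction to lifting $M_A$ to $R_{A'}$ lies
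in $\Ext^2_R(M,M)\otimes J$. If it vanishes, the liftings form a torsor
under $\Ext^1_R(M,M)\otimes J$. Adding $s\otimes j$ to $f_{A'}$ changes the
obstruction by $\pm s\chi_M\otimes j$. So the obstruction to lifting the
pair lies in
\begin{equation}\label{obs}
\bigl(\Ext^2_R(M,M)/P\chi_M\bigr)\otimes J\, .
\end{equation}
Lifting the resolution of $M$ gives a deformation $\Omega M_A$ of
$\Omega M$. This operation is compatible with obstructions and torsors,
through the maps in \eqref{tate}; see e.g. \cite{il}.

When $A$ is graded, we say that an element of degree $-k$ has {\it weight}
$k$. A deformation is {\it homogeneous} if $R_A$ and $M_A$ are graded
compatibly with $A$. If $J$ has weight $k$, then for homogeneous
deformations only the degree $k$ parts of the groups above occur. We write
$\Def^0_{R,M}$ for the functor of homogeneous deformations over algebras
concentrated in weight zero.

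\begin{lemma}\label{syzygy}
Let $M$ be Cohen--Macaulay of dimension $4-c$, and suppose that
$\Tor^R_{c-2}(M^\vee,M)_k=0$ for $k\le w$. Consider homogeneous
deformations over algebras whose weights are at most $w$. Given $R_{A'}$
and $M_A$, every lifting of $\Omega M_A$ to $R_{A'}$ comes from a lifting
of $M_A$ to $R_{A'}$. In particular every deformation of $\Omega M$ comes
from one of $M$.
\end{lemma}
\begin{proof}
By \eqref{tate}, in degrees $k\le w$ the map on $\Ext^2$ is injective and
the map on $\Ext^1$ is surjective.
\end{proof}

Now let $E$ be maximal Cohen--Macaulay. Then $\Ext^1_R(E,E)$ has finite
length, so $\Def_{R,E}$ has a hull. Since obstructions and torsors are
graded, all choices in Schlessinger's construction can be made homogeneous
(\cite{pi}, \cite{ri}). Thus the hull is $H=\CC[[u_1,\dots,u_n]]/{\mathfrak
b}$, where the $u_i$ have the weights of a homogeneous basis of the tangent
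space and ${\mathfrak b}\subset(u)^2$ is homogeneous. The versal family is
homogeneous, and it is versal also among homogeneous deformations.

\begin{definition}
We call $(R,E)$ a {\it good pair} if
\begin{enumerate}
\item[(i)] it has no non-trivial first order deformation of negative
weight;
\item[(ii)] whenever $A'$ has non-negative weights and $J$ has positive
weights, every homogeneous deformation of $(R,E)$ over $A$ lifts to $A'$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{good}
If $(R,E)$ is a good pair, then
\begin{enumerate}
\item[(i)] $\Def_{R,E}$ is stably isomorphic to $\Def^0_{R,E}$;
\item[(ii)] in every deformation $(R_A,E_A)$, homogeneous or not, $R_A$ is
isomorphic as a deformation to $P_A/(f_A)$ with $f_A\in\m^dP_A$.
\end{enumerate}
\end{proposition}
\begin{proof}
All the $u_i$ have non-negative weight. The equation in the versal family
is $f+\sum u^\alpha s_\alpha$, where $\deg s_\alpha$ is $d$ plus the weight
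of $u^\alpha$. This proves (ii).

Let ${\mathfrak b}_0$ be the ideal generated by the weight zero part of
$\mathfrak b$, and put
$$A'=\CC[[u]]/({\mathfrak b}_0+(u){\mathfrak b}+(u)^m)\to
A=\CC[[u]]/({\mathfrak b}+(u)^m)\, .$$
This is a small extension whose kernel has positive weights. So the versal
family lifts to $A'$, and by versality $H\to A$ lifts to $H\to A'$. The
resulting map $\CC[[u]]\to A'$ agrees with the projection on $(u)^2$, and
it kills $\mathfrak b$. Letting $m$ grow we get ${\mathfrak b}={\mathfrak
b}_0$. Thus $H$ is a power series ring over its weight zero part, which is
the hull of $\Def^0_{R,E}$.
\end{proof}

\section{Bourbaki ideals and surface singularities}\label{bourbaki}

\subsection{The singularity attached to a module}\label{attached}
Let $E$ be a maximal Cohen--Macaulay $R$-module of rank $\rho$ which is not
free. Since $\Pic Y$ is generated by $\cO_Y(1)$, we have $\rho\ge 2$. After
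a twist the bundle $\widetilde E$ is globally generated. Then $\rho-1$
general sections become dependent along a smooth curve, or nowhere. (The
next degeneracy locus has expected codimension six.) As $H^1(\cO_Y(k))=0$
for all $k$, we get an exact sequence
\begin{equation}\label{bseq}
0\to R^{\rho-1}\xrightarrow{\sigma}E\xrightarrow{\tau}I\to 0\, ,
\end{equation}
in which we have omitted the shifts. Here $I\subset R$ is the saturated
ideal of the curve, and $\tau$ is the exterior product with the $\rho-1$
sections.

Since $E$ is not free, $I\ne R$. By \eqref{bseq} the depth of $I$ is at
least three, so $R/I$ is Cohen--Macaulay of dimension two. It is regular
outside the vertex. Hence
$$X=\Spec R/I\subset\CC^5$$
is a normal surface singularity. We say that $X$ is {\it attached} to
$(R,E)$.

\subsection{Comparison of deformations}
Set $Z=\Spec R$ and let $\Def_{X\subset Z}$ be the functor of deformations
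of the inclusion, in which both $X$ and $Z$ may deform. Both are smooth
outside the origin, so this functor has a hull.

\begin{proposition}\label{compare}
There are smooth morphisms
$$\Def_X\leftarrow\Def_{X\subset Z}\to\Def_{R,E}\, .$$
\end{proposition}
\begin{proof}
Suppose $X_A\subset Z_A\subset\Spec P_A$ and a lifting $X_{A'}$ are given.
The embedding of $X_A$ lifts, and by flatness $f_A$ lifts to the ideal of
$X_{A'}$. So the first map is smooth.

Next we define the second map. As $\Ext^1_R(E,R)=0$, the $\rho-1$ classes
defining \eqref{bseq} generate $\Ext^1_R(I,R)$. Let $I_A\subset R_A$ be the
ideal of $X_A$. Since $\Ext^2_R(I,R)=0$, the formation of
$\Ext^1_{R_A}(I_A,R_A)$ commutes with base change. So our classes lift to
generators of this module, and they define an extension
$$0\to R_A^{\rho-1}\xrightarrow{\sigma_A}E_A\xrightarrow{\tau_A}I_A\to 0\,
.$$
Two choices of liftings differ by a matrix which reduces to the identity.
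Thus the deformation $(R_A,E_A)$ is well defined.

Suppose a lifting $(R_{A'},E_{A'})$ is given, and choose any lifting
$\sigma_{A'}$ of $\sigma_A$. On $U=Z\setminus\{0\}$ the module $E_A$ is
locally free. On $U\setminus X$ the map $\tau_A$ is the exterior product
with $\sigma_A$ followed by an isomorphism $\theta:\det E_A\to\cO_{Z_A}$.
Since $X$ has codimension two in $Z$, both $\theta$ and its inverse extend
to $U$. Now $H^1(U,\cO_Z)=H^2_\m(R)=0$, so $\theta$ lifts to $A'$. Together
with $\sigma_{A'}$ this gives a lifting of $\tau_A$ on $U$, which extends
over the origin because $R$ has depth at least two. We obtain a complex
$$0\to R_{A'}^{\rho-1}\to E_{A'}\to R_{A'}$$
of $A'$-flat modules which reduces to a resolution of $R/I$. It is
therefore a resolution of a flat quotient of $R_{A'}$, and this quotient is
the required lifting of $X_A$.
\end{proof}

\section{The construction}\label{construction}

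We fix $(B,b)$, and take $C$ and $L$ from Lemma~\ref{curve}. Our aim is a
good pair for which $\Def^0_{R,E}$ is stably isomorphic to $W_{C,L}$.

\subsection{A module supported on a surface}
Embed $C$ in $\PP^4$ by five general sections of a line bundle $\cO_C(1)$
of very large degree. This embedding has nothing to do with the one in
Lemma~\ref{curve}. Put $L'=\omega_C\otimes L^{-1}$. We may assume the
following.
\begin{enumerate}
\item[(C1)] For $k\ge 1$ the groups $H^0(L(-k))$, $H^1(L(k))$ and
$H^1(\cO_C(k))$ vanish.
\item[(C2)] For $k\ge 0$ the map $H^0(L)\otimes H^0(L'(k))\to
H^0(\omega_C(k))$ is surjective.
\item[(C3)] Three general linear forms define injective maps
$H^0(L)^3\to H^0(L(1))$ and $H^0(L')^3\to H^0(L'(1))$.
\end{enumerate}
Indeed, (C2) is Lemma~\ref{curve}~(ii) for $k=0$. For $k\ge 1$ it follows
from the vanishing of $H^1$ for high twists of the kernel of
$H^0(L)\otimes\cO_C\to L$. Condition (C3) is open. It holds for three
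sections vanishing to orders $0$, $m$ and $2m$ at a point, where $m$
exceeds the degrees of $L$ and $L'$.

Next choose a hypersurface $Y=V(f)\supset C$ of degree $d\ge 6$ such that
\begin{enumerate}
\item[(Y1)] $Y$ is smooth and $H^1(\cI_{C/\PP^4}(k))=0$ for $k\ge d$;
\item[(Y2)] $H^0(\cN_{C/Y}(k))=0$ for $k<0$.
\end{enumerate}
A general $f$ in the ideal of $C$ has these properties for every
sufficiently large $d$. Only (Y2) needs a comment. It says that the section
$df$ of $\cN^*_{C/\PP^4}(d)$ defines an injective map
$H^0(\cN_{C/\PP^4}(-1))\to H^0(\cO_C(d-1))$. The source is finite
dimensional, so its elements are separated by finitely many conormal
vectors at distinct points. For $d\gg 0$ we can prescribe these as values
of $df$.

We define
$$M=\bigoplus_k H^0(C,L(k))\, .$$
This is a Cohen--Macaulay $R$-module of dimension two with
$\omega_M=\bigoplus_k H^0(L'(k))$. By (C1) both modules vanish in negative
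degrees. Thus $M^\vee$ lives in degrees $\ge d-5$. By (C1) and (C2) the
multiplication map
\begin{equation}\label{petri}
M\otimes\omega_M\to\bigoplus_k H^0(\omega_C(k))
\end{equation}
is surjective. Set $E_M=\Omega M$.

\begin{proposition}\label{EM}
The module $E_M$ has the following properties.
\begin{enumerate}
\item[(i)] $\Ext^1_R(E_M,E_M)_k=0$ for $k<0$.
\item[(ii)] $\Def^0_{R,E_M}$ is stably isomorphic to $W_{C,L}$.
\item[(iii)] $\Ext^2_R(E_M,E_M)_k=P_{d+k}\,\chi_{E_M}$ for $k>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use \eqref{tate} with $c=2$. Note that $M^\vee\otimes M$ vanishes in
degrees $\le 0$.

For (i) it is therefore enough to split an extension $0\to M(k)\to M'\to
M\to 0$ of graded $R$-modules with $k<0$. We have
$\sExt^1_Y(L,L)\simeq\cN_{C/Y}$. By (Y2) the associated sequence of sheaves
is locally split, so it is given by a class $\eta\in H^1(\cO_C(k))$. All
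sections of all the $L(j)$ lift, so their cup products with $\eta$ vanish.
By Serre duality $\eta$ is orthogonal to the image of \eqref{petri}. Hence
$\eta=0$ and the sequence of sheaves splits. The three modules have depth
two, so they are recovered from their sheaves, and the extension splits.

By Lemma~\ref{syzygy} the map $\Def^0_{R,M}\to\Def^0_{R,E_M}$ is smooth.
The sheaf of a graded deformation $M_A$ is flat and locally generated by
one element. So it is a line bundle $L_A$ on a flat deformation
$C_A\subset Y_A$, and $M_A=\bigoplus H^0(L_A(k))$ by induction on the
length of $A$. Conversely, let $L_A$ be given. By (C1) and base change,
$\bigoplus H^0(L_A(k))$ is a deformation of $M$ exactly when $H^0(L_A)\to
H^0(L)$ is onto. This gives a map $\Def^0_{R,M}\to W_{C,L}$. It is smooth,
because $\cO_C(1)$ lifts, its sections lift by (C1), and $f_A$ lifts by
(Y1). This proves (ii).

By \eqref{tate} any class in (iii) comes from some
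$\xi\in\Ext^2_R(M,M)_k$, which we may change by an element of
$M^\vee\otimes M$. The Tate cohomology has finite length, so
$M^\vee\otimes M$ and $\Ext^2_R(M,M)$ define the same sheaf on $Y$, namely
$\omega_C(5-d)$. By \eqref{petri} every section of a twist of this sheaf
comes from $M^\vee\otimes M$. We may thus assume that $\xi$ vanishes
outside the origin. The same is then true of its image $\xi'$ in
$\Ext^2_P(M,M)_k$. Consider the maps
$$\Ext^2_P(M,M)_k\to\Ext^2_{\PP^4}(L,L(k))\to
H^0(\sExt^2_{\PP^4}(L,L(k)))\, .$$
The first is injective by \eqref{local}, as $(M\otimes\omega_M)_{-k}=0$.
The second is injective because $H^1(\cN_{C/\PP^4}(k))=0$; the normal
bundle is a quotient of $\cO_C(1)^5$. So $\xi'=0$. By \eqref{change} we get
$\xi=h\chi_M$ with $h\in\Hom_R(M,M)_{d+k}=H^0(\cO_C(d+k))$. By (Y1) the
section $h$ is the restriction of a polynomial.
\end{proof}

\subsection{A module supported on lines}\label{lines}
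Set $V=\CC^5$. We take a finite index set
$\Gamma=\Gamma_1\sqcup\Gamma_2\sqcup\Gamma_3$ and say that $i\in\Gamma_m$
has {\it level} $m$. The sets $\Gamma_1$ and $\Gamma_2$ are large. For each
subset of $\Gamma_2$ which omits at most one element we put two indices $l$
in $\Gamma_3$, and we denote the subset by $\Delta_l$. Define a
$\Gamma\times\Gamma$ matrix $\nu$ by
$$\nu_{ij}=1\quad(i\in\Gamma_1,\ j\in\Gamma_2)\, ,\qquad
\nu_{jl}=1\quad(l\in\Gamma_3,\ j\in\Delta_l)\, ,$$
and all other entries zero.

For each $i\in\Gamma$ choose two general points $a_i,b_i\in Y$. We regard
them as vectors in $V$ with $x_0=1$. Let $\Pi_i\subset V$ be the plane they
span and $\pi_i=a_i\wedge b_i$. A general line in $\PP^4$ meets $Y$
transversally in $d$ points, so the $\Pi_i$ are general planes. We may
therefore assume the following.
\begin{enumerate}
\item[(G1)] The line $\PP(\Pi_i)$ is transversal to $Y$ and misses $C$, and
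its three equations satisfy (C3).
\item[(G2)] For $i\ne j$ we have $\Pi_i\cap\Pi_j=0$. For fixed $i$, any
three of the hyperplanes $\Pi_i+\Pi_j$ intersect in $\Pi_i$.
\item[(G3)] No non-zero form of degree $d-1$ vanishes at all $a_j$ with
$j\in\Gamma_2$.
\item[(G4)] The $\pi_j$ with $j\in\Gamma_2$ span $\bigwedge^2V$. If a
linear map $\Theta:\bigwedge^2V\to\bigwedge^3V$ satisfies
$\Theta(\pi)\in\pi\wedge V$ for $\pi=\pi_i$, $i\in\Gamma_1$, then it does
so for all decomposable $\pi$.
\end{enumerate}
The last condition holds for large $\Gamma_1$, because each $\pi$ imposes
linear conditions on the finite dimensional space of maps $\Theta$.

\begin{lemma}\label{planes}
Let $v_i\in V$, $i\in\Gamma$, satisfy $v_i-v_j\in\Pi_i+\Pi_j$ whenever
$\nu_{ij}=1$. Then there is a $v\in V$ with $v_i-v\in\Pi_i$ for all $i$.
\end{lemma}
\begin{proof}
Put $\theta_i=\pi_i\wedge v_i$. For $i\in\Gamma_1$ and $j\in\Gamma_2$ the
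hypothesis reads $\theta_i\wedge\pi_j=\theta_j\wedge\pi_i$. Since the
$\pi_j$ span, every linear relation among the $\pi_i$, $i\in\Gamma_1$, also
holds among the $\theta_i$. So $\theta_i=\Theta(\pi_i)$ for a linear map
$\Theta$. By (G4) this map defines a global section of the universal
quotient bundle on the Grassmannian of planes in $V$. Every such section
comes from a vector $v\in V$. This proves the statement for level one. For
levels two and three it now follows in turn from (G2).
\end{proof}

Let $\overline N=\bigoplus_p\CC[t]e_p$, where $p$ runs through all the
$a_i$ and $b_i$ and $\deg e_p=0$. We make it an $R$-module by letting a
linear form $x$ act on $e_p$ as $x(p)t$. Let $N\subset\overline N$ be the
submodule which equals $\overline N$ in positive degrees, and whose degree
zero part $N_0$ has the basis
$$e_{a_j}+e_{b_j}+\sum_i\nu_{ij}e_{b_i}\, ,\qquad j\in\Gamma\, .$$
If we order $\Gamma$ by increasing level, we get a filtration of $N$ with
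quotients
$$N^i=P/(\ell_1,\ell_2,\ell_3,q)\, ,$$
the homogeneous coordinate rings of the sets $\{a_i,b_i\}$. Here the
$\ell_\mu$ are the equations of $\Pi_i$ and $q$ is a quadric. We have
$\omega_{N^i}\simeq N^i$. So $N$ is Cohen--Macaulay of dimension one, and
$\omega_N$ also has a filtration with quotients $N^i$. It follows that
\begin{equation}\label{torN}
\Tor_1^R(N,\omega_N)_k=0\quad(k\le 0)\, ,\qquad
\Tor_1^R(N^\vee,N)_k=0\quad(k\le d-5)\, .
\end{equation}

\begin{lemma}\label{negative}
Let $k<0$. Then $\Ext^1_R(N,N)_k=0$. If $s\in P_{d+k}$ and $s\chi_N=0$,
then $s$ is a linear combination of the partial derivatives of $f$.
\end{lemma}
\begin{proof}
Consider pairs $(s,N')$, where $s\in P$ and $N'$ is a first order
deformation of the $P$-module $N$ which is annihilated by $f+\epsilon s$.
They form a graded submodule of $P(d)\oplus\Ext^1_P(N,N)$. A form $s$
occurs if and only if $s\chi_N=0$, and the pairs with $s=0$ make up
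$\Ext^1_R(N,N)$. Translation by $v\in V$ gives a pair of degree $-1$ with
$s=-df(v)$, and this is non-zero when $v\ne 0$. For $k=-1$ it is therefore
enough to show that every pair is a translation.

The module $N$ is free over $\CC[x_0]=\CC[t]$. So we may identify $N'$ with
$N[\epsilon]$ in such a way that $x_0$ acts as before and $x_\mu$ acts as
$x_\mu+\epsilon\phi_\mu$ for $\mu=1,\dots,4$. Each $\phi_\mu$ is
$\CC[t]$-linear of degree zero. In the basis $e_p$ it is a constant matrix
which preserves $N_0$. We combine the four matrices into one matrix $\phi$
with entries in the hyperplane $x_0=0$ of $V$. The operators
$x_\mu+\epsilon\phi_\mu$ commute, and this says that
\begin{equation}\label{commute}
\phi_{pp'}\in\CC\,(p-p')\qquad\text{for }p\ne p'\, .
\end{equation}
The diagonal entries of the equation $f+\epsilon s=0$ are
\begin{equation}\label{diag}
s(p)+df_p(\phi_{pp})=0\, .
\end{equation}
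The entry $\phi_{pp}$ is the displacement of the line $\CC p$. In
particular $\phi_{pp}\equiv v$ modulo $\CC p$ for the translation by $v$.

We may change the identification by $1+\epsilon t^{-1}g$, where $g$ is any
constant matrix which kills $N_0$ and has image in $N_0$. This adds
$\pm g_{pp'}(p-p')$ to $\phi_{pp'}$. The entries $g_{a_ib_j}$ can be chosen
freely, so by \eqref{commute} we may assume that all $\phi_{a_ib_j}$
vanish. Write
$$\alpha_{ij}=\phi_{a_ia_j}\, ,\qquad\beta_{ij}=\phi_{b_ib_j}\, ,\qquad
\gamma_{ij}=\phi_{b_ia_j}\, .$$
Since $N_0$ is the graph of $1+\nu$, it is preserved by $\phi$ if and only
if
\begin{equation}\label{graph}
\gamma_{ij}+\beta_{ij}-\alpha_{ij}=(\nu\alpha-\beta\nu)_{ij}
\qquad\text{for all }i,j\, .
\end{equation}
For $i\ne j$ the three terms on the left are multiples of the independent
vectors $b_i-a_j$, $b_i-b_j$ and $a_i-a_j$ of $\Pi_i+\Pi_j$. So they are
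determined by the right hand side.

Call the level of $j$ minus the level of $i$ the {\it height} of the entry
$(i,j)$. The right hand side of \eqref{graph} involves only entries whose
height is one less. By induction all entries of negative height vanish, and
so do the off-diagonal entries of height zero. For $i=j$ we get
$\alpha_{ii}-\beta_{ii}=\gamma_{ii}\in\Pi_i$. In height one the equation is
\begin{equation}\label{heightone}
\gamma_{ij}+\beta_{ij}-\alpha_{ij}=\nu_{ij}(\alpha_{jj}-\beta_{ii})\, .
\end{equation}
Thus Lemma~\ref{planes} applies to $v_i=\alpha_{ii}$. After subtracting a
translation we may assume that
$$\alpha_{ii}=\mu_i(b_i-a_i)\, ,\qquad\beta_{ii}=\lambda_i(a_i-b_i)$$
with $\lambda_i,\mu_i\in\CC$. Comparing the coefficients of $a_i$ and $b_j$
in \eqref{heightone}, we find in height one
$$\alpha_{ij}=\nu_{ij}\lambda_i(a_i-a_j)\, ,\qquad
\beta_{ij}=\nu_{ij}\mu_j(b_j-b_i)\, .$$

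Put $w_j=\lambda_ja_j-\mu_jb_j$. For $i\in\Gamma_1$ and $l\in\Gamma_3$
equation \eqref{graph} now gives
$$\sum_{j\in\Delta_l}w_j\in\Pi_i+\Pi_l\, .$$
Letting $i$ vary we see from (G2) that the sum lies in $\Pi_l$. There are
two indices $l$ with the same $\Delta_l$, so the sum is zero. Comparing the
subsets $\Gamma_2$ and $\Gamma_2\setminus\{j\}$ we get $w_j=0$, hence
$\alpha_{jj}=0$, for all $j\in\Gamma_2$. By \eqref{diag} and (G3) it
follows that $s=0$. Now \eqref{diag} and the transversality in (G1) show
that all $\lambda_i$ and $\mu_i$ vanish. By \eqref{graph} we get $\phi=0$.
This settles the case $k=-1$.

Let $k\le -2$ and $s\chi_N=0$. By the case just treated, $P_{-k-1}s$ lies
in the five-dimensional span of the partial derivatives. If $s\ne 0$, this
forces $k=-2$ and makes $s$ a common factor of the partials. That is
impossible since $Y$ is smooth.

It remains to see that $\Ext^1_R(N^i,N^j)_k=0$ for $k\le -2$. This group is
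a quotient of $\Hom_R((\ell_1,\ell_2,\ell_3,q)R,N^j)_k$. Such a
homomorphism kills the $\ell_\mu$ and sends $q$ to a constant. Suppose the
constant is not zero. Then the $\ell_\mu$ annihilate $N^j$, so $i=j$.
Writing $f=\sum\ell_\mu g_\mu+qh$, we see that also $h$ annihilates $N^i$.
This contradicts transversality.
\end{proof}

In non-negative weights $N$ imposes no condition on the hypersurface.

\begin{lemma}\label{follows}
Suppose $J$ has weight $k\ge 0$. Then a homogeneous deformation $N_A$ lifts
to every homogeneous lifting $R_{A'}$ of $R_A$.
\end{lemma}
\begin{proof}
By \eqref{local} and \eqref{torN}, $\Ext^2_R(N,N)_k$ injects into
$\Ext^2_Y(\widetilde N,\widetilde N(k))$. The support of $\widetilde N$ is
finite and misses $x_0=0$, so we may compute the obstruction after
inverting $x_0$. There $N_A$ is a line bundle on a smooth affine curve in a
smooth affine scheme over $A$. The curve, its embedding and the line bundle
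all lift.
\end{proof}

\subsection{The sum of the two modules}
We set
$$E_N=(\Omega N)(-1)\, ,\qquad E=E_M\oplus E_N\, .$$
The shift is chosen to make both halves of the next lemma true.

\begin{lemma}\label{cross}
We have $\Ext^1_R(E_M,E_N)_k=0$ for $k<0$, and $\Ext^2_R(E_M,E_N)_k=0$ for
$k\ge 0$.
\end{lemma}
\begin{proof}
By \eqref{tate} with $c=2$ it is enough to prove this with $M$ and
$N^i(-1)$ in place of $E_M$ and $E_N$. Their sheaves have disjoint
supports. So by \eqref{local} the group $\Ext^m_R(M,N^i(-1))_k$ is dual to
$\Tor^R_{m-1}(M,N^i)_{1-k}$. We must show that $\Tor_1^R(M,N^i)$ vanishes
in degrees $\le 1$, and that $M\otimes N^i$ vanishes in degrees $\ge 2$.

In degrees $\le 1$ the first module is a subquotient of the kernel of
$(\ell_1,\ell_2,\ell_3):M_0^3\to M_1$. This kernel is zero by (C3).

The Koszul complex of the $\ell_\mu$ is exact on $C$. It shows that
$M_{j-1}^3\to M_j$ is onto if
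$$H^1(L(j-3))\to H^1(L(j-2))^3$$
is onto. For $j\ge 3$ the target vanishes. For $j=2$ the map is dual to the
second injective map in (C3).
\end{proof}

\begin{theorem}\label{pair}
The pair $(R,E)$ is good, and $\Def^0_{R,E}$ is stably isomorphic to
$W_{C,L}$.
\end{theorem}
\begin{proof}
Lemma~\ref{cross} and \eqref{serre} give
\begin{equation}\label{back}
\Ext^1_R(E_N,E_M)_k=0\qquad\text{for }k\le d-5\, .
\end{equation}
By Lemma~\ref{negative}, \eqref{tate} and \eqref{torN} we have
$\Ext^1_R(E_N,E_N)_k=0$ for $k<0$. Together with Proposition~\ref{EM}~(i)
and Lemma~\ref{cross}, and then \eqref{serre} again, this yields
\begin{equation}\label{ends}
\Ext^1_R(E,E)_k=0\quad(k<0)\, ,\qquad\Ext^2_R(E,E)_k=0\quad(k>d-5)\, .
\end{equation}

Consider a first order deformation of $(R,E)$ of weight $k<0$, with
equation $f+\epsilon s$. Then $s\chi_E=0$. The class $\chi_E$ is the direct
sum of $\chi_{E_M}$ and $\chi_{E_N}$, so $s\chi_{E_N}=0$. By \eqref{tate}
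and \eqref{torN} we get $s\chi_N=0$. Lemma~\ref{negative} allows us to
remove $s$ by a translation. The deformation is then trivial by
\eqref{ends}. This is the first condition for a good pair.

Next we restrict to homogeneous deformations over algebras with weights
between $0$ and $d-5$. Let $G$ be the functor of deformations of $R$
together with the sequence
$$0\to E_N\to E\to E_M\to 0\, ,$$
which is not required to remain split. We claim that both forgetful maps
\begin{equation}\label{roof}
\Def_{R,E}\leftarrow G\to\Def_{R,E_M}
\end{equation}
are smooth on this category. We may assume that $J$ has a single weight
$k$. Given $E_{A'}$, the obstruction to lifting the flat quotient $E_{M,A}$
of $E_A$ lies in $\Ext^1_R(E_N,E_M)_k\otimes J$. This is zero by
\eqref{back}, so the first map is smooth. For the second, let $R_{A'}$ and
$E_{M,A'}$ be given. By Lemma~\ref{syzygy} and \eqref{torN}, $E_{N,A}$
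comes from a deformation of $N$. So it lifts to $R_{A'}$ by
Lemma~\ref{follows}. The obstruction to lifting the extension class lies in
$\Ext^2_R(E_M,E_N)_k\otimes J$, which is zero by Lemma~\ref{cross}. This
proves the claim.

In weight zero the three functors in \eqref{roof} have hulls. So the second
statement of the theorem follows from Proposition~\ref{EM}~(ii).

Finally let $A'$ have non-negative weights and let $J$ have weight $k>0$.
We must lift a homogeneous deformation of $(R,E)$ from $A$ to $A'$. If
$k>d-5$, there is no obstruction by \eqref{ends}. If $k\le d-5$, the
obstruction does not change when we divide $A'$ and $A$ by their elements
of weight $>d-5$. So we may use \eqref{roof}. The deformation comes from an
element of $G(A)$. Its image in $\Def_{R,E_M}(A)$ lifts to $A'$ by
\eqref{obs} and Proposition~\ref{EM}~(iii). Hence the element of $G(A)$
lifts, and so does the deformation we started with.
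\end{proof}

\section{The base space and the nearby fibres}

Let $(R,E)$ be the pair of Theorem~\ref{pair}. The module $E$ is not free,
since otherwise it would lift to $f+\epsilon=0$. Let $X\subset\CC^5$ be a
normal surface singularity attached to $(R,E)$ as in
Section~\ref{attached}. Recall that $d$ may be taken as large as we like.

\subsection{The base space}

\begin{theorem}\label{base}
The hull of $\Def_X$ is stably isomorphic to $\widehat{\cO}_{B_\CC,b}$.
\end{theorem}
\begin{proof}
The functors $\Def_X$, $\Def_{R,E}$, $\Def^0_{R,E}$ and $W_{C,L}$ are
stably isomorphic by Proposition~\ref{compare}, Proposition~\ref{good} and
Theorem~\ref{pair}. Now apply Lemma~\ref{curve}.
\end{proof}

By Artin approximation the same statement holds for the analytic germs,
which is how we formulated it in the introduction.

\subsection{The nearby fibres}

\begin{theorem}\label{fibres}
Let ${\mathcal X}\subset\CC^5\times T$ be a small representative of a
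deformation of $X$ over an analytic germ $(T,0)$. For every $t$ near $0$
there is a point $x\in X_t$ such that the ideal of $X_t$ in
$\cO_{\CC^5,x}$ is contained in $\m_x^d$.
\end{theorem}
\begin{proof}
Let $g_0,\dots,g_n$ generate the ideal of $\mathcal X$, with $g_0$ lifting
$f$. Put
$$F=g_0+\sum_{i=0}^n\lambda_ig_i\, .$$
Over $T'=(T\times\CC^{n+1},0)$ the inclusion of ${\mathcal
X}\times\CC^{n+1}$ in $V(F)$ is a deformation of $X\subset Z$. Let
$\Sigma\subset\CC^5\times T'$ be the germ defined by all derivatives of $F$
of order less than $d$ with respect to $x_0,\dots,x_4$. Its fibre over $0$
is the origin, so it is finite over $T'$.

Over each infinitesimal neighbourhood of $0\in T'$, the hypersurface $V(F)$
carries a deformation of $E$ by Proposition~\ref{compare}. By
Proposition~\ref{good}~(ii) it has multiplicity $d$ along a section. Thus
$\Sigma\to T'$ has a section over each such neighbourhood, and
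$\cO_{T'}\to\cO_\Sigma$ is injective. Being finite, $\Sigma\to T'$ is
surjective. So for all small $t$ and $\lambda$ the function $F_{t,\lambda}$
vanishes to order at least $d$ at some point near the origin.

Fix $t$. By Bertini's theorem $V(F_{t,\lambda})$ is smooth outside $X_t$
for almost all $\lambda$. At a smooth point of $X_t$ the vanishing of
$dF_{t,\lambda}$ imposes three independent conditions on $\lambda$, and
$X_t$ has dimension two. So for almost all $\lambda$ the singular points of
$V(F_{t,\lambda})$ lie among the finitely many singular points of $X_t$.
For each of these points $x$, the $\lambda$ with $F_{t,\lambda}\in\m_x^d$
form an affine subspace. One of the subspaces must be all of $\CC^{n+1}$.
At the corresponding point every $g_i$ vanishes to order at least $d$.
\end{proof}

The germ $(X_t,x)$ is Cohen--Macaulay. Cutting it with two general
hyperplanes, we see that it has embedding dimension five and multiplicity
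at least $\binom{d+2}{3}$.

\subsection{Some consequences}
Since normal surface singularities in $\CC^4$ are smoothable, we get

\begin{corollary}
The smallest embedding dimension of a non-smoothable normal surface
singularity is five.
\end{corollary}

For the next statement take $B$ to be a point, $\Spec\QQ[u]/(u^2)$, or a
union of distinct lines through the origin of the plane.

\begin{corollary}
There are non-smoothable normal surface singularities in $\CC^5$ whose
versal base space is smooth. There are others whose base space is
irreducible and nowhere reduced, and others whose base space is reduced
with any prescribed number of components. In each case one may require that
all nearby fibres have a point of multiplicity above any given bound.
\end{corollary}

\begin{remark}
Our singularities are neither rational nor Gorenstein, since in $\CC^5$
both kinds are smoothable. Their multiplicities are very large, and we have
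not determined the least multiplicity of a non-smoothable normal surface
singularity in $\CC^5$. For Gorenstein singularities the first embedding
dimension where the same behaviour is possible is six. The construction
given here does not decide that case.
\end{remark}

\begin{thebibliography}{dJvS91}

\bibitem[Art74]{ar}
M.~Artin, \emph{Algebraic construction of Brieskorn's resolutions}, J.
Algebra \textbf{29} (1974), 330--348.

\bibitem[Buc21]{bu}
R.-O. Buchweitz, \emph{Maximal Cohen--Macaulay modules and Tate
cohomology}, Math. Surveys Monogr., vol. 262, Amer. Math. Soc., 2021.

\bibitem[CG01]{cg}
J.~A. Christophersen and T.~S. Gustavsen, \emph{On infinitesimal
deformations and obstructions for rational surface singularities}, J.
Algebraic Geom. \textbf{10} (2001), 179--198.

\bibitem[dJvS91]{js}
T.~de~Jong and D.~van Straten, \emph{On the base space of a semi-universal
deformation of rational quadruple points}, Ann. of Math. \textbf{134}
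(1991), 653--678.

\bibitem[FP96]{fp}
B.~Fantechi and R.~Pardini, \emph{On the Hilbert scheme of curves in
higher-dimensional projective space}, Manuscripta Math. \textbf{90} (1996),
1--15.

\bibitem[Gre82]{gr1}
G.-M. Greuel, \emph{On deformation of curves and a formula of Deligne},
Algebraic geometry (La R\'abida, 1981), Lecture Notes in Math., vol. 961,
Springer, 1982, pp.~141--168.

\bibitem[Gre19]{gr2}
G.-M. Greuel, \emph{Deformation and smoothing of singularities},
arXiv:1903.03661.

\bibitem[HK87]{hk}
J.~Herzog and M.~K\"uhl, \emph{Maximal Cohen--Macaulay modules over
Gorenstein rings and Bourbaki sequences}, Commutative algebra and
combinatorics, Adv. Stud. Pure Math., vol.~11, 1987, pp.~65--92.

\bibitem[Iar72]{ia}
A.~Iarrobino, \emph{Reducibility of the families of $0$-dimensional schemes
on a variety}, Invent. Math. \textbf{15} (1972), 72--77.

\bibitem[Ile21]{il}
R.~Ile, \emph{Deformation theory of Cohen--Macaulay approximation}, J.
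Algebra \textbf{568} (2021).

\bibitem[Jel20]{je}
J.~Jelisiejew, \emph{Pathologies on the Hilbert scheme of points}, Invent.
Math. \textbf{220} (2020), 581--610.

\bibitem[Mum73]{mu}
D.~Mumford, \emph{A remark on the paper of M. Schlessinger}, Rice Univ.
Studies \textbf{59} (1973), 113--117.

\bibitem[Pin74]{pi}
H.~Pinkham, \emph{Deformations of algebraic varieties with $G_m$ action},
Ast\'erisque \textbf{20} (1974).

\bibitem[PS26]{ps}
H.~Park and D.~Shin, \emph{Smoothing components of normal surface
singularities and Koll\'ar's conjecture}, arXiv:2612.16025.

\bibitem[Rim80]{ri}
D.~S. Rim, \emph{Equivariant $G$-structure on versal deformations}, Trans.
Amer. Math. Soc. \textbf{257} (1980), 217--226.

\bibitem[Sch68]{s1}
M.~Schlessinger, \emph{Functors of Artin rings}, Trans. Amer. Math. Soc.
\textbf{130} (1968), 208--222.

\bibitem[Sch71]{s2}
M.~Schlessinger, \emph{Rigidity of quotient singularities}, Invent. Math.
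\textbf{14} (1971), 17--26.

\bibitem[Sch77]{sch}
M.~Schaps, \emph{Deformations of Cohen--Macaulay schemes of codimension $2$
and non-singular deformations of space curves}, Amer. J. Math. \textbf{99}
(1977), 669--685.

\bibitem[Vak06]{va}
R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved
deformation spaces}, Invent. Math. \textbf{164} (2006), 569--590.

\bibitem[Wah81]{wa}
J.~Wahl, \emph{Smoothings of normal surface singularities}, Topology
\textbf{20} (1981), 219--246.

\bibitem[Wal79]{wal}
R.~Waldi, \emph{Deformation von Gorenstein-Singularit\"aten der Kodimension
$3$}, Math. Ann. \textbf{242} (1979), 201--208.

\end{thebibliography}
\end{document}
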